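\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{framed}
\usepackage{xspace}
\usepackage[round]{natbib}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}
\crefname{condition}{condition}{conditions}

\newcommand{\veps}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\alg}{\texttt{greedy-round}\xspace}

\title{Greedy rounding for $k$-means:\\ ratio $11/4$ and improved bi-criteria approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  This paper studies a greedy method for Euclidean $k$-means, in arbitrary dimension,
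  that is guided by a fractional clustering.
  Each round adds the center that minimizes a surrogate objective,
  in which the current cost is offset by the savings still available from fractional clusters.
  For each fixed $\varepsilon>0$, this leads to three polynomial-time guarantees.
  \begin{itemize}
    \item
      With at most $k$ centers, the approximation ratio is $11/4+\varepsilon$.
      The best previous ratio was $11/3+\varepsilon$.
    \item
      With at most $k+t$ centers, for any integer $t\geq0$, the ratio is $1+\frac74e^{-t/k}+\varepsilon$.
      In particular, $\lceil1.56k\rceil$ centers give ratio $2+\varepsilon$,
      and $k+\lceil k\ln(2/\varepsilon)\rceil$ centers give ratio $1+\varepsilon$.
    \item
      If centers must come from a given finite set, the method deterministically selects
      $k+\mathcal{O}(\varepsilon^{-4}\log(2/\varepsilon))$ of them, at a cost of at most
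      $11/4+\varepsilon$ times the value of the standard linear relaxation.
  \end{itemize}
  The main new ingredient is a scheme for sharing the cost of closing a fractional cluster among its points.
  It replaces the point-by-point analysis of earlier rounding methods.
\end{abstract}

\section{Introduction}

Let $X$ be a collection of $n$ points in $\bbR^d$.
The $k$-means cost of a set of centers $C\subseteq\bbR^d$ is
\[
  \phi_X(C) \ := \ \sum_{x\in X}\min_{c\in C}\Delta(x,c)\,,
  \qquad\text{where}\quad \Delta(x,c) \ := \ \|x-c\|_2^2\,,
\]
and $\OPT_k$ denotes the least cost attainable with $k$ centers.
When $k$ and $d$ are part of the input, approximating $\OPT_k$ within some constant
factor above one is NP-hard \citep{ACKS}.
A bi-criteria approximation may use more than $k$ centers, but it is still compared with $\OPT_k$.
The question is which ratio can be achieved for each budget of centers.

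\citet{HT} showed that greedily adding centers from a suitable candidate set gives ratio
$1+\veps$ with $\cO(k\log(1/\veps))$ centers.
More precisely, $t$ greedy rounds turn an initial solution of ratio $\alpha$ into one of ratio
$1+(\alpha-1)e^{-t/k}+\veps$.
The trade-off therefore depends on the size and cost of the initial solution, for which they suggest
$\cO(k)$ centers from \texttt{kmeans++}.
The best known solution with $k$ centers has $\alpha=11/3+\veps$ \citep{ByrkaB}.

The present work improves the entire trade-off, including its endpoint at $k$ centers.
The initial centers are also chosen greedily, but the objective in these rounds is a surrogate for $\phi_X$
built from a linear relaxation.

\paragraph{Results for $k$-means.}
Here the centers may lie anywhere in $\bbR^d$.
\begin{itemize}[leftmargin=*]
  \item
    Ratio $11/4+\veps$ is achieved with at most $k$ centers (cf.~\Cref{thm:main}).
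  \item
    Ratio $1+\frac74e^{-t/k}+\veps$ is achieved with at most $k+t$ centers, initialization included
    (cf.~\Cref{thm:main}).
    The table below compares this with earlier bounds; entries are rounded up and $\veps$ is omitted.
\end{itemize}
\begin{center}
  \begin{tabular}{l|ccc}
    Number of centers & $k$ & $2k$ & $3k$\\
    \hline
    \citet{MMSW} & -- & 2.59 & 1.40\\
    \citet{HT}, initialized by \citet{ByrkaB} & 3.67 & 1.99 & 1.37\\
    \Cref{thm:main} & 2.75 & 1.65 & 1.24
  \end{tabular}
\end{center}
The improvement is in cost and number of centers, and it concerns squared Euclidean distance only.
The running time is polynomial for fixed $\veps$, but larger than that of \citet{HT}.

\paragraph{Results for prescribed candidate centers.}
Here the input includes a finite set $Y\subseteq\bbR^d$ of permitted centers, for example $Y=X$.
\begin{itemize}[leftmargin=*]
  \item
    A deterministic method finds $k+\cO(\veps^{-4}\log(2/\veps))$ centers in $Y$ whose cost is at most
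    $11/4+\veps$ times the value of the standard relaxation (cf.~\Cref{thm:discrete}).
    Its running time is polynomial in both the input size and $1/\veps$.
\end{itemize}

\paragraph{Related works.}
The ratio for $k$-means with $k$ centers was reduced from $9+\veps$ \citep{Kanungo}
in a sequence of works that includes the bounds $6.357$ \citep{ANSW}, $5.912$ \citep{CEMN},
$4+\veps$ \citep{CCGGLW}, $3+\ln2+\veps$ \citep{Anand}, and $11/3+\veps$ \citep{ByrkaB}.

The closest work is the iterative randomized rounding of \citet{ByrkaA,ByrkaB}, and several ideas are taken from it.
The function $\Phi$ of \Cref{sec:greedy} is the sum over data points of their potential.
The plan of opening a fractional center while closing one unit of weight on average is theirs.
So is the device of splitting and biasing such moves to keep an exponential function of the number of centers under control.
Their analysis bounds the cost of each data point separately.
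A preprint of \citet{OpenAI} claims ratio $1+2/e+\veps$ for metric $k$-medians in the same framework,
also with a potential for each point.
What is new here is the rule deciding which clusters to close, and an analysis that transfers cost
between points (\Cref{lem:shares}).

Dividing the price of a center among its points is a standard primal--dual idea \citep{JV}.
The reason to expect a gain from averaging over points is that Hilbert space has Markov type~2 \citep{Ball}.
Thus three steps of a stationary reversible walk have at most $3$ times the mean squared displacement of one step,
where the triangle inequality would give $9$.
The calculation in \cref{eq:average} is modeled on this fact.
The final reduction from $k+\cO(1)$ centers to $k$ follows \citet{CEMN} and uses an algorithm of \citet{ABS}.

\paragraph{Organization.}
\Cref{sec:greedy} describes the method and analyzes it under an exchange condition.
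\Cref{sec:kmeans} verifies this condition with factor $11/4$ and derives the results above.
The appendices state two known tools and contain two deferred proofs.

\paragraph{Notation.}
Write $[N]:=\{1,\dots,N\}$, $[a]_+:=\max\{a,0\}$, and $\Delta(x,C):=\min_{c\in C}\Delta(x,c)$.
The norm $\|\cdot\|$ is Euclidean, and repeated points of $X$ count as distinct elements.
For a non-negative vector $y$, put $y(U):=\sum_{i\in U}y_i$ and $|y|:=\sum_iy_i$.
Inequalities between vectors are coordinate-wise.
All inputs, including $\veps$, are rational.

\section{Greedy rounding method}
\label{sec:greedy}

Fix a finite non-empty set $Y$ of candidate centers, and let $\LP$ be the value of the relaxation
\begin{equation}
  \label{eq:lp}
  \min\Big\{\sum_{x\in X}\sum_{c\in Y}z_{xc}\Delta(x,c)\ :\
  \sum_{c\in Y}z_{xc}=1\ \ \forall x,\quad 0\leq z_{xc}\leq o_c\ \ \forall x,c,\quad \sum_{c\in Y}o_c\leq k\Big\}\,.
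\end{equation}
This value is at most the cost of any $k$ centers from $Y$.
Take an optimal solution.
For each $c\in Y$ and each distinct positive value $a$ among $(z_{xc})_{x\in X}$,
form a cluster with center $c$ and point set $\{x:z_{xc}\geq a\}$.
Give it weight $a-a'$, where $a'$ is the next smaller value, or $0$ if there is none.
The result is a \emph{fractional clustering}: a list of $N\leq n|Y|$ pairs $(c_i,S_i)$ with weights $\bar y_i$ satisfying
\[
  \sum_{i:\,x\in S_i}\bar y_i=1\quad\forall x\in X\,,\qquad |\bar y|\leq k\,,\qquad L(\bar y)=\LP\,,
  \qquad\text{where}\quad L(y):=\sum_{i}y_i\,\phi_{S_i}(\{c_i\})\,.
\]

A \emph{state} is a pair $(C,y)$ with $\emptyset\neq C\subseteq Y$ and $0\leq y\leq\bar y$.
Given a factor $\alpha\geq1$, define
\[
  v_i(C) \ := \ \sum_{x\in S_i}\big[\Delta(x,C)-\alpha\Delta(x,c_i)\big]_+\,,
  \qquad
  \Phi(C,y) \ := \ \phi_X(C)-\sum_iy_iv_i(C)\,.
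\]
Thus $v_i(C)$ is the saving offered by cluster $i$ when its costs are inflated by $\alpha$.
With $m_x:=\sum_{i:\,x\in S_i}y_i\leq1$, an equivalent expression is
\begin{equation}
  \label{eq:Phi}
  \Phi(C,y) \ = \ \sum_{x\in X}\Big((1-m_x)\Delta(x,C)+\sum_{i:\,x\in S_i}y_i\min\{\Delta(x,C),\,\alpha\Delta(x,c_i)\}\Big)\,.
\end{equation}
In particular, $\Phi$ is non-negative, it does not increase when $C$ grows, and $\Phi(C,\bar y)\leq\alpha\LP$.

The surrogate objective adds two small terms to $\Phi$.
One rewards progress, and the other penalizes the number of centers.
Given $\veps\in(0,1)$, set
\[
  \delta:=\veps/600\,,\qquad \Gamma:=\lceil32/\delta^2\rceil\,,\qquad \theta:=\Gamma^{-2}\,.
\]
Let $f:\bbR\to\bbR_+$ agree with $Z\mapsto(1+\theta)^{Z-k}$ at the integers and be linear in between.
The objective in round $r$ is
\[
  \Psi_r(C,y) \ := \ \Phi(C,y)+\delta L(y)+\delta\,\LP\cdot f(r+|y|)\,.
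\]
The method appears in \Cref{fig:alg}.

\begin{figure}[t]
  \begin{framed}
    {\centering\textbf{Algorithm} \alg\par}
    \begin{itemize}[leftmargin=*,itemsep=0ex]
      \item[] \textbf{Input}: points $X$, candidates $Y$, budget $k$, factor $\alpha$, accuracy $\veps$.
      \item[] Solve \eqref{eq:lp} and form the fractional clustering.
        Set $r:=0$ and $y:=\bar y$, and let $C$ consist of any one element of $Y$.
      \item[] While $|y|\geq1$ and $L(y)>\delta\,\LP$:
        \begin{itemize}[itemsep=0ex]
          \item[$\bullet$] Find $c\in Y$ and $0\leq y'\leq\bar y$ minimizing $\Psi_{r+1}(C\cup\{c\},y')$.
          \item[$\bullet$] Set $C:=C\cup\{c\}$, $y:=y'$, and $r:=r+1$.
        \end{itemize}
      \item[] If $|y|<1$, add to $C$ the element of $Y$ that most reduces $\phi_X$.
        Otherwise, add the set $C'$ given by \Cref{lem:finish}.
      \item[] \textbf{Output}: $C$.
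    \end{itemize}
  \end{framed}
  \caption{Greedy rounding of a fractional clustering.}
  \label{fig:alg}
\end{figure}

The guarantee for \alg is conditional on the following exchange property.
It asks that opening $c_i$ can be paired with removing weights $w^i$ so that, on average,
the total weight is conserved and $\Phi$ does not increase.

\begin{condition}
  \label{cond:exchange}
  For every state $(C,y)$ with $|y|\geq1$, there are vectors $0\leq w^i\leq y$, one for each $i\in[N]$, such that
  \begin{enumerate}[label=\textup{(\alph*)},itemsep=0ex]
    \item $\sum_iy_iw^i=y$;
    \item $\sum_iy_i\big(\Phi(C\cup\{c_i\},\,y-w^i)-\Phi(C,y)\big)\leq0$;
    \item $\sum_iy_i\sum_jw^i_j\,v_j(C\cup\{c_i\})\leq2\Phi(C,y)$.
  \end{enumerate}
\end{condition}

\begin{theorem}
  \label{thm:greedy}
  Suppose \Cref{cond:exchange} holds with factor $\alpha\in[1,3]$, and let $\veps\in(0,1)$.
  Then \alg runs in time polynomial in the input size and $1/\veps$, and its output satisfies
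  \[
    |C| \ \leq \ k+2+2\Gamma^2\ln(4/\delta)
    \qquad\text{and}\qquad
    \phi_X(C) \ \leq \ (\alpha+\veps)\,\LP\,.
  \]
\end{theorem}

The proof rests on two lemmas.
The first shows that the surrogate objective never increases.

\begin{lemma}
  \label{lem:round}
  Suppose \Cref{cond:exchange} holds.
  Let $(C,y)$ be a state with $|y|\geq1$, $L(y)>\delta\,\LP$, and $\Phi(C,y)\leq4\,\LP$.
  Then for every $r$, there are $c\in Y$ and $0\leq y'\leq y$ with $\Psi_{r+1}(C\cup\{c\},y')\leq\Psi_r(C,y)$.
\end{lemma}
\begin{proof}
  Put $M_i:=|w^i|$ and $\eta:=4/\Gamma$.
  By (a), $\sum_iy_i(1-M_i)=0$.
  Let move $i$ lead to the state $(C\cup\{c_i\},\,y-s_iw^i)$ and have weight $\omega_i$, where
  \[
    (s_i,\omega_i) \ := \
    \begin{cases}
      (1,\ y_i) & \text{if } M_i\leq1\,,\\
      \big(\min\{1,\Gamma/M_i\},\ (1+\eta)y_i/s_i\big) & \text{if } M_i>1\,.
    \end{cases}
  \]
  Then $\omega_i\geq y_i$ and $y_i\leq\omega_is_i\leq(1+\eta)y_i$.
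  The weights are not all zero, so it suffices to show that the $\omega$-weighted sum of the changes in the objective is non-positive.
  The three terms of the objective are treated in turn.

  Move $i$ changes $\Phi$ by $s_iH_i-G_i$, where
  \[
    G_i:=\Phi(C,y)-\Phi(C\cup\{c_i\},y)\geq0\,,\qquad H_i:=\sum_jw^i_jv_j(C\cup\{c_i\})\geq0\,.
  \]
  By (b) and (c),
  \[
    \sum_i\omega_i(s_iH_i-G_i) \ \leq \ \sum_iy_i(H_i-G_i)+\eta\sum_iy_iH_i
    \ \leq \ 2\eta\,\Phi(C,y) \ \leq \ \delta^2\,\LP\,.
  \]
  This is offset by the second term, whose weighted change is, by (a),
  \[
    -\delta\sum_i\omega_is_iL(w^i) \ \leq \ -\delta L(y) \ \leq \ -\delta^2\,\LP\,.
  \]

  For the third term, move $i$ changes $Z:=r+|y|$ by $1-s_iM_i$.
  The right derivative $f'$ is positive and non-decreasing, and it is multiplied by $1+\theta$ when its argument grows by one.
  Put $\sigma:=(1+\theta)f'(Z)$.
  If $M_i\leq1$, the weighted change in $f$ is at most $\sigma y_i(1-M_i)$.
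  If $M_i>1$, then $Z$ decreases by $s_iM_i-1\in(0,\Gamma-1]$, and the slope of $f$ along the way is at least $\sigma(1+\theta)^{-\Gamma}$.
  Also, $M_i-1/s_i\geq(1-1/\Gamma)(M_i-1)$ and $(1+\theta)^{-\Gamma}\geq1-1/\Gamma$.
  The weighted decrease in $f$ is therefore at least
  \[
    \sigma(1+\theta)^{-\Gamma}(1+\eta)\,y_i\Big(M_i-\frac1{s_i}\Big)
    \ \geq \ \sigma\Big(1+\frac4\Gamma\Big)\Big(1-\frac1\Gamma\Big)^2y_i(M_i-1)
    \ \geq \ \sigma y_i(M_i-1)\,,
  \]
  since $\Gamma\geq4$.
  In total, the weighted change in $f$ is at most $\sigma\sum_iy_i(1-M_i)=0$.
\end{proof}

The second lemma rounds the remaining weights once $L(y)$ is small.
It loses a large constant on $L(y)$, but nothing on the first term of \cref{eq:Phi}.
Its proof is in \Cref{app:finish}.

\begin{lemma}
  \label{lem:finish}
  Given a state $(C,y)$, one can find in deterministic polynomial time a set $C'\subseteq Y$ with $|C'|\leq\lceil|y|\rceil$ and
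  \[
    \phi_X(C\cup C') \ \leq \ \sum_{x\in X}(1-m_x)\Delta(x,C)+576\,L(y) \ \leq \ \Phi(C,y)+576\,L(y)\,.
  \]
\end{lemma}

\begin{proof}[Proof of \Cref{thm:greedy}]
  If $\LP=0$, the loop is skipped, and \Cref{lem:finish} gives cost zero with at most $k+1$ centers.
  Assume $\LP>0$.
  Initially $\Psi_0\leq(\alpha+2\delta)\LP\leq4\,\LP$.
  All three terms of the objective are non-negative, so \Cref{lem:round} and induction give
  $\Psi_r(C,y)\leq(\alpha+2\delta)\LP$ throughout the loop.
  By convexity $f(Z)\geq(1+\theta)^{Z-k}$ for all real $Z$, and hence
  \[
    r+|y| \ \leq \ k+\frac{\ln(4/\delta)}{\ln(1+\theta)} \ \leq \ k+2\Gamma^2\ln(4/\delta)\,.
  \]
  This bounds the number of rounds, and the output has at most $r+|y|+2$ centers.
  Since $f$ is convex and piecewise linear, each round amounts to one linear program of polynomial size per $c\in Y$.

  If the loop ends with $|y|\geq1$, then $L(y)\leq\delta\,\LP$, and \Cref{lem:finish} bounds the cost by
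  $(\alpha+578\delta)\LP\leq(\alpha+\veps)\LP$.
  If it ends with $|y|<1$, consider adding at most one random center, equal to $c_i$ with probability $y_i$.
  By \cref{eq:Phi} and $\alpha\geq1$, the expected cost is at most $\Phi(C,y)\leq(\alpha+\veps)\LP$.
  The best single center does at least as well.
\end{proof}

\section{Euclidean $k$-means problems}
\label{sec:kmeans}

The only geometric fact needed in \Cref{sec:greedy} is the triangle inequality.
This section uses the inner product as well.
From now on, $\alpha:=11/4$.

\begin{theorem}
  \label{thm:discrete}
  \Cref{cond:exchange} holds with $\alpha=11/4$ for all finite $X,Y\subseteq\bbR^d$.
  Consequently, for $\veps\in(0,1)$, \alg returns $k+\cO(\veps^{-4}\log(2/\veps))$ centers from $Y$
  with cost at most $(11/4+\veps)\,\LP$.
\end{theorem}

The main step concerns a single cluster, translated so that its center is the origin.
For $x,c,g\in\bbR^d$, define
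\[
  e(x,c) \ := \ \|x-c\|^2-\tfrac{11}4\|x\|^2\,,
  \qquad
  E(x,c,g) \ := \ \tfrac78\Big(\|c\|^2-2\ip{g}{c-x}-\tfrac12\|g\|^2\Big)\,.
\]
Thus $e(x,c)$ is the change in the charge of $x$ when it leaves the cluster for a new center $c$.
In the next lemma, $\tau_x$ plays the same role for the nearest existing center.
The set $I$ consists of the points that also belong to the cluster of $c$,
and $h(c,I)$ is the cost of closing the cluster when $c$ opens.
The lemma divides a price $\lambda$ into shares $\beta_x$, which may be negative.
The same shares must work for every $c$ and $I$.

\begin{lemma}
  \label{lem:shares}
  Let $S$ be a finite non-empty collection of points in $\bbR^d$, let $\tau_x\geq0$ for $x\in S$,
  and let $\lambda\leq\sum_{x\in S}\tau_x$ be a real number.
  For $c\in\bbR^d$ and $I\subseteq S$, put
  \[
    h(c,I) \ := \ \sum_{x\in I}[e(x,c)]_++\sum_{x\in S\setminus I}\min\{\tau_x,e(x,c)\}\,.
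  \]
  Then there are numbers $\beta_x\leq\tau_x+\frac74\|x\|^2$ with $\sum_{x\in S}\beta_x=\lambda$,
  and vectors $g_x\in\bbR^d$, such that for all $c$ and $I$,
  \begin{equation}
    \label{eq:shares}
    \sum_{x\in I}\Big(\beta_x-[e(x,c)]_+-E(x,c,g_x)\Big) \ \leq \ \big[\lambda-h(c,I)\big]_+\,.
  \end{equation}
\end{lemma}

The lemma is proved in \Cref{sec:shares}.
The theorem follows by applying it to each cluster and regrouping the resulting sum by data point.

\begin{proof}[Proof of \Cref{thm:discrete}]
  By \Cref{thm:greedy}, only the first statement needs proof.
  Fix a state $(C,y)$ with $|y|\geq1$, and write $b_x:=\Delta(x,C)$.
  Define
  \begin{align*}
    T_j&:=\{x\in S_j:\alpha\Delta(x,c_j)\leq b_x\}\,, & F_x&:=\{j:x\in T_j\}\,,\\
    \mu_x&:=y(F_x)\leq1\,, & \ell_x&:=\sum_{j\in F_x}y_j\Delta(x,c_j)\,.
  \end{align*}
  Points of $S_j\setminus T_j$ contribute nothing to $v_j(C')$ for any $C'\supseteq C$.
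  Hence $S_j$ may be replaced by $T_j$ in every evaluation of $v_j$ or $\Phi$ below.
  In particular,
  \[
    \Phi(C,y) \ = \ \sum_x\big((1-\mu_x)b_x+\alpha\ell_x\big)\,.
  \]
  For $x\in T_j$, set $\tau_{xj}:=b_x-\alpha\Delta(x,c_j)\geq0$ and $e_{xij}:=\Delta(x,c_i)-\alpha\Delta(x,c_j)$.
  Also set
  \[
    h_{ij} \ := \ \sum_{x\in T_j\cap T_i}[e_{xij}]_++\sum_{x\in T_j\setminus T_i}\min\{\tau_{xj},e_{xij}\}\,.
  \]
  If $x\in T_j\cap T_i$, then $\Delta(x,c_i)\leq b_x$, so $e_{xij}\leq\tau_{xj}$.
  Therefore $h_{ij}\leq\sum_{x\in T_j}\tau_{xj}$.

  \emph{The closing rule.}
  For each $j$, choose $\pi_{ij}\in[0,1]$ to minimize $\sum_iy_i\pi_{ij}h_{ij}$ subject to $\sum_iy_i\pi_{ij}=1$.
  This is feasible since $|y|\geq1$, and it is solved by taking the indices $i$ in non-decreasing order of $h_{ij}$.
  If $\lambda_j$ is the last value of $h_{ij}$ used, then $\lambda_j\leq\sum_{x\in T_j}\tau_{xj}$ and
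  \begin{equation}
    \label{eq:threshold}
    \sum_iy_i\pi_{ij}h_{ij} \ = \ \lambda_j-\sum_iy_i[\lambda_j-h_{ij}]_+\,.
  \end{equation}
  Put $w^i_j:=\pi_{ij}y_j$, so that part (a) of \Cref{cond:exchange} holds.
  The other two parts will follow from the inequality $H\leq G$, where
  \[
    H:=\sum_{i,j}y_iy_j\pi_{ij}h_{ij}\,,
    \qquad
    G:=\sum_x\Big((1-\mu_x)(\mu_xb_x-\ell_x)+\sum_{i,j\in F_x}y_iy_j[-e_{xij}]_+\Big)\,.
  \]

  \emph{Proof that $H\leq G$.}
  Clusters with $T_j=\emptyset$ contribute zero to $H$.
  To each other cluster, apply \Cref{lem:shares} with $c_j$ as the origin, $S=T_j$, $\tau_x=\tau_{xj}$, and $\lambda=\lambda_j$.
  This gives shares $\beta_{xj}\leq b_x-\Delta(x,c_j)$ and vectors $g_{xj}$.
  Write
  \[
    E_{xij} \ := \ \tfrac78\Big(\|c_i-c_j\|^2-2\ip{g_{xj}}{c_i-x}-\tfrac12\|g_{xj}\|^2\Big)\,.
  \]
  In \cref{eq:threshold}, substitute $\lambda_j=\sum_{x\in T_j}\beta_{xj}$ for the first term,
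  and bound each positive part from below by \cref{eq:shares} with center $c_i$ and $I=T_j\cap T_i$.
  Multiplying by $y_j$ and summing over $j$ yields
  \begin{align}
    H
    & \ \leq \ \sum_jy_j\sum_{x\in T_j}\Big((1-\mu_x)\beta_{xj}+\sum_{i\in F_x}y_i\big([e_{xij}]_++E_{xij}\big)\Big)
    \notag\\
    & \ \leq \ \sum_x\Big((1-\mu_x)(\mu_xb_x-\ell_x)+\sum_{i,j\in F_x}y_iy_j\big([e_{xij}]_++E_{xij}\big)\Big)\,.
    \label{eq:H}
  \end{align}
  Now fix $x$, and put $\bar a:=\sum_{i\in F_x}y_i(c_i-x)$ and $\bar g:=\sum_{j\in F_x}y_jg_{xj}$.
  The Cauchy--Schwarz inequality gives $\|\bar g\|^2\leq\mu_x\sum_{j\in F_x}y_j\|g_{xj}\|^2$.
  Hence
  \begin{align}
    \sum_{i,j\in F_x}y_iy_jE_{xij}
    & \ \leq \ \tfrac78\Big(2\mu_x\ell_x-2\|\bar a\|^2-2\ip{\bar g}{\bar a}-\tfrac12\|\bar g\|^2\Big)
    \notag\\
    & \ = \ \tfrac74\Big(\mu_x\ell_x-\|\bar a+\tfrac12\bar g\|^2\Big)
    \ \leq \ (\alpha-1)\mu_x\ell_x
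    \ = \ -\sum_{i,j\in F_x}y_iy_je_{xij}\,.
    \label{eq:average}
  \end{align}
  Since $[e]_+-e=[-e]_+$, \cref{eq:H,eq:average} give $H\leq G$.

  \emph{Part \textup{(b)}.}
  Fix $i$, and put $b_x':=\min\{b_x,\Delta(x,c_i)\}$.
  For $x\in T_j$, one has $b_x'-\alpha\Delta(x,c_j)=\min\{\tau_{xj},e_{xij}\}$.
  By \cref{eq:Phi}, the difference $\Phi(C\cup\{c_i\},y-w^i)-\Phi(C,y)$ therefore equals
  \[
    \sum_x\Big((1-\mu_x)(b_x'-b_x)
    +\sum_{j\in F_x}y_j\big(\pi_{ij}\min\{\tau_{xj},e_{xij}\}-(1-\pi_{ij})[-e_{xij}]_+\big)\Big)\,.
  \]
  If $x\in T_i$, then $b_x'=\Delta(x,c_i)$, and the factor multiplying $y_j$ equals $\pi_{ij}[e_{xij}]_+-[-e_{xij}]_+$.
  If $x\notin T_i$, then $b_x'\leq b_x$, and that factor is at most $\pi_{ij}\min\{\tau_{xj},e_{xij}\}$.
  So the difference is at most
  \[
    \sum_jy_j\pi_{ij}h_{ij}
    -\sum_{x\in T_i}\Big((1-\mu_x)\big(b_x-\Delta(x,c_i)\big)+\sum_{j\in F_x}y_j[-e_{xij}]_+\Big)\,.
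  \]
  Multiplying by $y_i$ and summing over $i$ gives $H-G\leq0$.

  \emph{Part \textup{(c)}.}
  The bound $[-e_{xij}]_+\leq\alpha\Delta(x,c_j)$ implies both $G\leq\Phi(C,y)$ and
  \[
    v_j(C\cup\{c_i\}) \ = \ \sum_{x\in T_j}\big[\min\{\tau_{xj},e_{xij}\}\big]_+
    \ \leq \ h_{ij}+\alpha\,\phi_{T_j}(\{c_j\})\,.
  \]
  The left side of (c) is thus at most $H+\alpha\sum_x\ell_x\leq2\Phi(C,y)$.
\end{proof}

\subsection{Sharing the price of a cluster among its points}
\label{sec:shares}

The shares in \Cref{lem:shares} are built from the function
\[
  \rho(x,g) \ := \ \tfrac38\|x\|^2+\tfrac34\|x-g\|^2\,.
\]
A point that can leave cheaply for an existing center receives the share $\tau_x$.
Each remaining point receives $\nu-\rho(x,g)$, where $\nu$ is a common level and $g$ is the mean of those remaining points.
The definition is circular, so the proof uses a fixed point.
The required geometry consists of three inequalities, verified in \Cref{app:quadratic}.

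\begin{lemma}
  \label{lem:quadratic}
  Let $c,g\in\bbR^d$, $p\in[0,1]$, and $q:=1-p$.
  There exist $K\in\bbR$ and $z\in\bbR^d$ such that every $x\in\bbR^d$ satisfies
  \begin{align}
    e(x,c)+\rho(x,g)+2\ip{z}{x-g} & \ \leq \ K\,, \label{eq:q1}\\
    q\Big(K-\rho(x,g)-[e(x,c)]_+\Big)+2p\ip{z}{x-g} & \ \leq \ E(x,c,g)\,, \label{eq:q2}\\
    q\Big(K-\rho(x,g)-\tfrac74\|x\|^2-[e(x,c)]_+\Big) & \ \leq \ E(x,c,0)\,. \label{eq:q3}
  \end{align}
\end{lemma}

\begin{proof}[Proof of \Cref{lem:shares}]
  For $\nu\in\bbR$, $g\in\operatorname{conv}(S)$, and $\chi\in[0,1]^S$, define
  \[
    s_x:=\tau_x+\tfrac74\|x\|^2+\rho(x,g)-\nu\,,
    \qquad
    \beta_x:=\chi_x\big(\nu-\rho(x,g)\big)+(1-\chi_x)\tau_x\,.
  \]
  The first step is to choose $(\nu,g,\chi)$ so that
  \begin{equation}
    \label{eq:fixed}
    s_x<0\Rightarrow\chi_x=0\,,\qquad
    s_x>0\Rightarrow\chi_x=1\,,\qquad
    \sum_{x\in S}\chi_x(x-g)=0\,,\qquad
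    \sum_{x\in S}\beta_x=\lambda\,.
  \end{equation}
  Take $V>|\lambda|$ so large that $\nu=V$ forces $s_x<0$ for all $x\in S$ and $g\in\operatorname{conv}(S)$.
  Consider the map
  \[
    (\nu,g,\chi) \ \mapsto \
    \Big(\nu+\lambda-\sum_{x\in S}\beta_x\,,\quad g+\frac1{|S|}\sum_{x\in S}\chi_x(x-g)\,,\quad(\chi_x+s_x)_{x\in S}\Big)\,,
  \]
  with the first coordinate clipped to $[-V,V]$ and the last ones clipped to $[0,1]$.
  It sends the compact convex set $[-V,V]\times\operatorname{conv}(S)\times[0,1]^S$ continuously into itself.
  By Brouwer's theorem it has a fixed point, and any fixed point satisfies the first three parts of \cref{eq:fixed}.
  If $\sum_x\beta_x<\lambda$ there, then $\nu=V$, so every $\chi_x=0$ and $\sum_x\beta_x=\sum_x\tau_x\geq\lambda$.
  If $\sum_x\beta_x>\lambda$, then $\nu=-V$, so every $\chi_x=1$ and $\sum_x\beta_x\leq-V<\lambda$.
  Both cases are contradictory, so the last part holds as well.
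  (The algorithm never computes this fixed point.)

  The first two parts of \cref{eq:fixed} give, respectively,
  \begin{equation}
    \label{eq:beta}
    \beta_x \ \leq \ \tau_x+\tfrac74\|x\|^2
    \qquad\text{and}\qquad
    \beta_x \ \leq \ \nu-\rho(x,g)-\tfrac74(1-\chi_x)\|x\|^2\,.
  \end{equation}
  Set $g_x:=\chi_xg$.
  Since $E$ is concave in its last argument,
  \begin{equation}
    \label{eq:concave}
    E(x,c,g_x) \ \geq \ \chi_xE(x,c,g)+(1-\chi_x)E(x,c,0)\,.
  \end{equation}

  It remains to check \cref{eq:shares}, which is trivial for $I=\emptyset$.
  Fix $c$ and $I\neq\emptyset$, and abbreviate $e_x:=e(x,c)$.
  Put $m:=\sum_{x\in S\setminus I}\chi_x$, $p:=|I|/(|I|+m)$, and $q:=1-p$, so that $pm=q|I|$.
  Take $K$ and $z$ from \Cref{lem:quadratic}.
  Since $\min\{\tau_x,e_x\}\leq\chi_xe_x+(1-\chi_x)\tau_x$,
  \begin{align*}
    \sum_{x\in S\setminus I}\big(\beta_x-\min\{\tau_x,e_x\}\big)
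    & \ \geq \ \sum_{x\in S\setminus I}\chi_x\big(\nu-\rho(x,g)-e_x\big)\\
    & \ \geq \ m(\nu-K)+2\sum_{x\in S\setminus I}\chi_x\ip{z}{x-g}
    && \text{(by \cref{eq:q1})}\\
    & \ = \ m(\nu-K)-2\sum_{x\in I}\chi_x\ip{z}{x-g}
    && \text{(by \cref{eq:fixed})}\,.
  \end{align*}
  Adding $\sum_{x\in I}(\beta_x-[e_x]_+)$ and multiplying by $p$ gives
  \[
    p\big(\lambda-h(c,I)\big) \ \geq \ \sum_{x\in I}\big(\beta_x-[e_x]_+-R_x\big)\,,
    \qquad
    R_x:=q\big(K-\nu+\beta_x-[e_x]_+\big)+2p\chi_x\ip{z}{x-g}\,.
  \]
  By the second part of \cref{eq:beta}, $R_x$ is at most $\chi_x$ times the left side of \cref{eq:q2}
  plus $1-\chi_x$ times the left side of \cref{eq:q3}.
  Hence $R_x\leq E(x,c,g_x)$ by \cref{eq:concave}.
  As $p(\lambda-h(c,I))\leq[\lambda-h(c,I)]_+$, \cref{eq:shares} follows.
\end{proof}

\subsection{Unrestricted centers and exact budgets}
\label{sec:exact}

Two known tools, stated in \Cref{app:tools}, remove the restriction to a finite candidate set and the constant surplus of centers.
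Any further budget is then spent on the greedy rounds of \citet{HT}.

\begin{theorem}
  \label{thm:main}
  For every fixed $\veps\in(0,1)$, there is a polynomial-time algorithm that, given $X\subseteq\bbR^d$ and integers
  $k\geq1$ and $t\geq0$, returns a set $C$ of at most $k+t$ centers with
  \[
    \phi_X(C) \ \leq \ \Big(1+\frac74\,e^{-t/k}+\veps\Big)\OPT_k\,.
  \]
  In particular, Euclidean $k$-means has a polynomial-time $(11/4+\veps)$-approximation algorithm.
\end{theorem}
\begin{proof}
  Assume $k+t<n$, since otherwise $C=X$ has cost zero.
  After rescaling, it suffices to prove the bound with $\cO(\veps)$ in place of $\veps$.
  Let $Y$ be the set of means of all sequences of $\lceil1/\veps\rceil$ points of $X$.
  By \Cref{lem:inaba}, the relaxation \eqref{eq:lp} with any budget $k'$ has value at most $(1+\veps)\OPT_{k'}$.
  So \Cref{thm:discrete} gives at most $k'+B$ centers of cost at most $(11/4+\cO(\veps))\OPT_{k'}$,
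  where the positive integer $B$ depends only on $\veps$.

  First consider $t=0$.
  Put $k_0:=\max\{1,k-B\}$ and $\zeta:=\veps/B$, and compute the following solutions.
  \begin{itemize}[itemsep=0ex]
    \item If $k>B$, run \alg with budget $k_0$. Otherwise $k_0=1$; take the mean of $X$.
    \item For each $k'\in\{k_0+1,\dots,k\}$, run the algorithm of \Cref{thm:abs} with parameters $k',\zeta,\veps$,
      halting it if it exceeds its time bound.
  \end{itemize}
  Let $C_0$ be the cheapest of these solutions having at most $k$ centers.
  Call $k'\in\{k_0+1,\dots,k\}$ \emph{stable} if $\OPT_{k'-1}>(1+\zeta)\OPT_{k'}$.
  If no $k'$ is stable, then $\OPT_{k_0}\leq(1+\zeta)^B\OPT_k\leq e^\veps\OPT_k$,
  and the first solution costs at most $(11/4+\cO(\veps))\OPT_k$.
  Otherwise the largest stable $k'$ satisfies $\OPT_{k'}\leq e^\veps\OPT_k$,
  and the solution for $k'$ costs at most $(1+\veps)e^\veps\OPT_k$.
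  In both cases $\phi_X(C_0)\leq(11/4+\cO(\veps))\OPT_k$.

  For $s=1,\dots,t$, obtain $C_s$ from $C_{s-1}$ by adding the element of $Y$ that most reduces $\phi_X$.
  These rounds are analyzed as in \citet[Lemma 2.1]{HT}.
  By \Cref{lem:inaba}, there are a partition $A_1,\dots,A_k$ of $X$ and centers $a_1,\dots,a_k\in Y$ with
  $\sum_j\phi_{A_j}(\{a_j\})\leq(1+\veps)\OPT_k$.
  Adding $a_j$ saves at least $\phi_{A_j}(C_{s-1})-\phi_{A_j}(\{a_j\})$, so averaging over $j$ gives
  \[
    \phi_X(C_s)-(1+\veps)\OPT_k \ \leq \ \Big(1-\frac1k\Big)\Big(\phi_X(C_{s-1})-(1+\veps)\OPT_k\Big)\,.
  \]
  Therefore $\phi_X(C_t)\leq\big(1+\frac74e^{-t/k}+\cO(\veps)\big)\OPT_k$.
\end{proof}

Since $\ln(7/4)<0.56$, taking $t=\lceil0.56k\rceil$ gives ratio $2+\veps$.
Taking $t=\lceil k\ln(2/\veps)\rceil$ and accuracy $\veps/8$ gives ratio $1+\veps$.

\appendix
\crefalias{section}{appendix}

\section{Technical tools}
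\label{app:tools}

\begin{lemma}[\citealp{Inaba}]
  \label{lem:inaba}
  Let $A\subseteq\bbR^d$ be finite and non-empty, and let $m\geq1$ be an integer.
  Some sequence of $m$ points of $A$, with repetitions allowed, has a mean $a$ satisfying
  $\phi_A(\{a\})\leq(1+1/m)\min_{c\in\bbR^d}\phi_A(\{c\})$.
\end{lemma}

\begin{theorem}[\citealp{ABS}]
  \label{thm:abs}
  For all fixed $\zeta,\veps>0$, there is a polynomial-time algorithm with the following guarantee.
  Given $X\subseteq\bbR^d$ and $k\geq2$ with $\OPT_{k-1}>(1+\zeta)\OPT_k$,
  it returns $k$ centers of cost at most $(1+\veps)\OPT_k$.
\end{theorem}

\section{Deferred proof from \Cref{sec:greedy}}
\label{app:finish}

The argument is a dependent rounding along a laminar family, a technique applied to clustering by \citet{CL}.
The family used here has one level for each distance scale.

\begin{proof}[Proof of \Cref{lem:finish}]
  Write $B(x,r):=\{i\in[N]:\|x-c_i\|\leq r\}$.
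  Choose $r_0>0$ below every non-zero distance $\|x-c_i\|$, and put $r_\ell:=4^\ell r_0$.
  Successively coarser partitions $\cP_0,\cP_1,\dots$ of $[N]$ are built so that the centers in each part of $\cP_\ell$
  have diameter at most $4r_\ell$.
  The construction ends at the first level $\ell\geq1$ for which $r_\ell$ exceeds all distances $\|x-c_i\|$,
  so the number of levels is polynomial in the input size.

  The partition $\cP_0$ groups together indices with the same center.
  For $\ell\geq1$ and $x\in X$, let $U_x$ be the union of the parts of $\cP_{\ell-1}$ that meet $B(x,r_\ell)$.
  Then $B(x,r_\ell)\subseteq U_x\subseteq B(x,2r_\ell)$.
  Scan the non-empty sets $U_x$ in non-increasing order of $y(U_x)$, keeping each one that is disjoint from those already kept.
  Let $\cP_\ell$ consist of the kept sets and the untouched parts of $\cP_{\ell-1}$.
  The diameter bound is preserved.
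  Moreover, each non-empty $U_x$ meets a kept set $U$ with $y(U)\geq y(U_x)$, and this $U$ lies in $B(x,6r_\ell)$.

  It follows that for every $x\in X$ and $r\geq0$ with $B(x,r)\neq\emptyset$, some part $U$ of some partition satisfies
  \begin{equation}
    \label{eq:part}
    U\subseteq B(x,24r)\qquad\text{and}\qquad y(U)\geq y(B(x,r))\,.
  \end{equation}
  Indeed, if $r\leq r_0$, then $B(x,r)$ is itself a part of $\cP_0$.
  Otherwise use the first level with $r_\ell\geq r$, or the last level if there is none.

  Order $[N]$ so that every part of every partition is contiguous.
  In this order, tile $[0,|y|)$ with half-open intervals of lengths $y_i$.
  Draw $\xi$ uniformly from $[0,1)$, and put $c_i$ in $C'$ whenever the interval of $i$ meets $\xi+\mathbb{Z}$.
  Then $|C'|\leq\lceil|y|\rceil$, and a part $U$ contains a selected index with probability $\min\{1,y(U)\}$.
  By \cref{eq:part}, for every $s\geq0$,
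  \begin{align*}
    \Pr[\Delta(x,C')>s]
    & \ \leq \ 1-\min\big\{1,\,y\big(B(x,\sqrt s/24)\big)\big\}\\
    & \ \leq \ 1-m_x+\sum_{i:\,x\in S_i}y_i\,\mathbf{1}\big[576\,\Delta(x,c_i)>s\big]\,,
  \end{align*}
  where $\Delta(x,\emptyset):=\infty$.
  Integrating over $s\in[0,\Delta(x,C)]$ and summing over $x$ proves the first inequality of the lemma in expectation.
  There are at most $N+1$ distinct outcomes as $\xi$ varies, so the best one can be found by enumeration.
  The second inequality follows from \cref{eq:Phi}.
\end{proof}

\section{Deferred proof from \Cref{sec:shares}}
\label{app:quadratic}

Two elementary facts are used below.
First, $2\ip{u}{v}-a\|u\|^2\leq\|v\|^2/a$ for $a>0$.
Second, $a\|u\|^2+2b\ip{u}{v}+a'\|v\|^2\geq0$ whenever $a>0$ and $aa'\geq b^2$.

\begin{proof}[Proof of \Cref{lem:quadratic}]
  Put $D:=c-g$ and $U:=D+\frac32g=c+\frac12g$, and choose
  \[
    z \ := \ qU+\tfrac78g\,,
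    \qquad
    K \ := \ \|D\|^2-\tfrac{19}8\|g\|^2+\tfrac85p^2\|U\|^2\,.
  \]
  In terms of $u:=x-g$,
  \begin{align*}
    e(x,c) & \ = \ \|D\|^2-\tfrac{11}4\|g\|^2-2\ip{u}{D+\tfrac{11}4g}-\tfrac74\|u\|^2\,,\\
    \rho(x,g) & \ = \ \tfrac38\|g\|^2+\tfrac34\ip{u}{g}+\tfrac98\|u\|^2\,,\\
    E(x,c,g) & \ = \ \tfrac78\big(\|D\|^2+\tfrac12\|g\|^2\big)+\tfrac74\ip{u}{g}\,.
  \end{align*}

  \emph{Proof of \cref{eq:q1}.}
  The left side equals $\|D\|^2-\frac{19}8\|g\|^2-2p\ip{u}{U}-\frac58\|u\|^2$, which is at most $K$.

  \emph{Proof of \cref{eq:q2}.}
  For any $\sigma\in[0,1]$, one has $[e]_+\geq\sigma e$.
  The left side is therefore at most $qW(p,\sigma)+\frac74\ip{u}{g}$, where
  \begin{align*}
    W(p,\sigma) \ := \ {}&(1-\sigma)\big(\|D\|^2-\tfrac{11}4\|g\|^2\big)+\tfrac85p^2\|D+\tfrac32g\|^2\\
    &+2\big\langle u,\ (p+\sigma)D+\big(\tfrac32p+\tfrac{11}4\sigma-\tfrac54\big)g\big\rangle-\tfrac{9-14\sigma}8\|u\|^2\,.
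  \end{align*}
  It suffices to find, for each $p$, numbers $\sigma\in[0,1]$ and $\gamma$ with
  \begin{equation}
    \label{eq:W}
    W(p,\sigma) \ \leq \ \gamma\big(\|D\|^2+\tfrac12\|g\|^2\big)
    \qquad\text{and}\qquad
    q\gamma \ \leq \ \tfrac78\,.
  \end{equation}
  For $\sigma<9/14$, maximizing over $u$ gives $W(p,\sigma)\leq Q_{11}\|D\|^2+2Q_{12}\ip{D}{g}+Q_{22}\|g\|^2$, where,
  with $\psi:=\frac32p+\frac{11}4\sigma-\frac54$,
  \begin{gather*}
    Q_{11}=1-\sigma+\frac85p^2+\frac{8(p+\sigma)^2}{9-14\sigma}\,,
    \qquad
    Q_{12}=\frac{12}5p^2+\frac{8(p+\sigma)\psi}{9-14\sigma}\,,\\
    Q_{22}=-\frac{11}4(1-\sigma)+\frac{18}5p^2+\frac{8\psi^2}{9-14\sigma}\,.
  \end{gather*}
  The table lists six exact triples $(p,\sigma,\gamma)$.
  Its other entries are rounded to the digits shown.
  \begin{center}
    \begin{tabular}{ccc|rrr|c}
      $p$ & $\sigma$ & $\gamma$ & $Q_{11}$ & $Q_{12}$ & $Q_{22}$ & $(\gamma-Q_{11})(\gamma/2-Q_{22})-Q_{12}^2$\\
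      \hline
      $0$    & $1/4$ & $0.865$ & $0.8409$ & $-0.2045$ & $-1.6023$ & $0.007$\\
      $0.2$  & $1/7$ & $1.065$ & $1.0555$ & $-0.1223$ & $-1.8584$ & $0.008$\\
      $0.4$  & $0$   & $1.415$ & $1.3982$ & $0.1529$  & $-1.7984$ & $0.019$\\
      $0.55$ & $0$   & $1.88$  & $1.7529$ & $0.5182$  & $-1.5004$ & $0.042$\\
      $0.7$  & $0$   & $2.72$  & $2.2196$ & $1.0516$  & $-0.9504$ & $0.050$\\
      $1$    & $0$   & $6.5$   & $3.4889$ & $2.6222$  & $0.9056$  & $0.183$
    \end{tabular}
  \end{center}
  In every row, $\gamma>Q_{11}$ and the last entry is positive.
  So the first inequality of \cref{eq:W} holds at these six triples.
  For any other $p$, define $\sigma$ and $\gamma$ by linear interpolation between consecutive rows.
  The inequality still holds, because $W$ is convex in $(p,\sigma)$ for fixed $u,D,g$.

  On the five intervals, $\gamma=a-bq$, with $(a,b)$ equal respectively to
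  \[
    (1.865,\,1)\,,\quad(2.465,\,1.75)\,,\quad(3.275,\,3.1)\,,\quad(4.4,\,5.6)\,,\quad(6.5,\,12.6)\,.
  \]
  In each case $q\gamma\leq a^2/(4b)<0.87<7/8$, which is the second inequality of \cref{eq:W}.

  \emph{Proof of \cref{eq:q3}.}
  By $[e]_+\geq\frac34e$, the expression multiplying $q$ is at most
  \[
    \tfrac14\|c\|^2-2\ip{c}{g}-\tfrac{17}8\|g\|^2+\tfrac85p^2\|U\|^2+\tfrac32\ip{x}{c+g}-\tfrac{25}{16}\|x\|^2\,.
  \]
  The last two terms total at most $\frac9{25}\|c+g\|^2$.
  The expression is thus bounded by
  \[
    J \ := \ 0.61\|c\|^2-1.28\ip{c}{g}-1.765\|g\|^2+1.6\,p^2\|c+\tfrac12g\|^2\,,
  \]
  where the decimals are exact.
  The difference $\frac78(1+4p^2)\|c\|^2-J$ is affine in $p^2$.
  At $p^2=0$ and $p^2=1$ it equals, respectively,
  \[
    0.265\|c\|^2+1.28\ip{c}{g}+1.765\|g\|^2
    \qquad\text{and}\qquad
    2.165\|c\|^2-0.32\ip{c}{g}+1.365\|g\|^2\,.
  \]
  Both are non-negative, since $0.265\cdot1.765>0.64^2$ and $2.165\cdot1.365>0.16^2$.
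  Finally $q(1+4p^2)=1-p(1-2p)^2\leq1$, so $qJ\leq\frac78\|c\|^2=E(x,c,0)$.
\end{proof}

\end{document}
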